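# Square-root operator growth in integrable spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every Yang–Baxter integrable nearest-neighbour spin chain, the $n$-fold commutator of the Hamiltonian with a local operator has norm at most $(C\sqrt n)^n$. Consequently, spectral measures have Gaussian tail bounds and Krylov complexity grows at most quadratically. For the spin operators of the XYZ chain we prove a matching lower bound at every positive temperature, for all couplings outside the known cases of bounded growth. In particular, the Lanczos coefficients of the Heisenberg chain satisfy $b_n\le C\sqrt n$ and $(b_1\cdots b_n)^{1/n}\ge c\sqrt n$. The upper bound comes from a support argument of Boos, Jimbo, Miwa and Smirnov, applied to the two Jacobi–Trudi formulas.

## 1. Introduction

### 1.1 The problem

Let $\mathcal A_{[a,b]}=\bigotimes_{j=a}^b M_d(\mathbb C)$, and let $\mathcal A$ be the union of these algebras, with the operator norm. A two-site operator $H_{12}$ defines the Liouvillian
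$$LX=\sum_{j\in\mathbb Z}[H_{j,j+1},X],\qquad X\in\mathcal A .$$

Suppose that $H_{12}$ is Hermitian, $\omega$ is a stationary state, and $\omega(A^*A)=1$. The *spectral measure* $\nu$ of $A$ is defined by $\omega(A^*e^{itL}A)=\int e^{itE}d\nu(E)$. For polynomials $P$,
$$\|P\|_\nu^2:=\int|P|^2d\nu=\omega\big((P(L)A)^*P(L)A\big).\tag{1}$$
Write $\mu_{2n}=\|E^n\|_\nu^2$, and let $P_n$ be the monic orthogonal polynomials of $\nu$. The *Lanczos coefficients* are given by $\|P_n\|_\nu=b_1\cdots b_n$. The *Krylov complexity* is $\mathcal K(t)=\sum_n n|\varphi_n(t)|^2$, where $\varphi_n(t)$ is the coefficient of $e^{itE}$ along $P_n/\|P_n\|_\nu$.

Interacting integrable chains are expected to have $b_n$ of order $\sqrt n$ and Gaussian spectral tails. Parker, Cao, Avdoshkin, Scaffidi and Altman [PCASA] observed the first behaviour numerically in the Heisenberg chain. LeBlond, Mallayya, Vidmar and Rigol [LMVR] observed the second in the XXZ chain. Avdoshkin and Dymarsky [AD] argued that operators in integrable chains spread only polynomially in imaginary time. Cao [C] noted that slow growth in Bethe-ansatz models was supported only by numerics. He called the analytic identification of interacting models with non-generic complexity growth an outstanding question.

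### 1.2 Previous results

To my knowledge, the best upper bound available for interacting integrable chains, including the Heisenberg chain, was the one valid for all chains:
$$\|L^nA\|\le (Cn/\log n)^n\|A\|\qquad(n\ge2).$$
It goes back to Araki [A]; see [Bo, PCASA, AD]. It gives spectral tails $e^{-c\Omega\log\Omega}$ and a doubly exponential bound on $\|e^{zL}A\|$. Cao [C] showed that this growth is attained in the mixed-field Ising chain, so locality alone cannot give more.

Square-root growth was known for string operators in free-fermion chains at infinite temperature; see [BJ, CP] and the appendix of [C]. The positivity method used for lower bounds in [C] does not apply to the interacting XXZ chain, as noted there.

### 1.3 New results

Call the chain *integrable* if there are two-site operators $G(u)$ and $R(u,v)$, holomorphic near the origin, such that $G(0)=1$, $G'(0)=H_{12}$, $R(0,0)$ is invertible, and
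$$R_{23}(u,v)\,G_{12}(u)\,G_{23}(v)=G_{12}(v)\,G_{23}(u)\,R_{12}(u,v).\tag{2}$$

Every regular solution $\check R(u,v)$ of the braided Yang–Baxter equation gives such a pair, with $R=\check R$ and $G(u)=\check R(u,0)$. Examples include the XYZ chain with its XXZ and XXX cases [B1], and the Hubbard chain [SW]. Moreover, Sanatani, Shiraishi and Ishii [SSI] showed that a regular analytic solution exists whenever $H_{12}$ is Hermitian and satisfies Reshetikhin's condition: $[H_{12}+H_{23},[H_{12},H_{23}]]=X_{23}-X_{12}$ for some two-site $X$.

Choose $\rho>0$ so that $G^{\pm1}$ are holomorphic on $|u|\le\rho$, and put
$$\Gamma=\rho^{-1}\max_{|u|=\rho}\|G(u)\|\,\|G(u)^{-1}\|.$$

**Theorem 1.** *In an integrable chain, let $A$ be supported on an interval of $\ell$ sites. Then for all $n\ge1$,*
$$\|L^nA\|\le\big(128\,\Gamma\,(\ell+\sqrt n)\big)^n\|A\|.$$

**Theorem 2.** *In the same setting, put $\kappa=128\,\Gamma(\ell+1)$. In (b)–(d) assume that $H_{12}$ is Hermitian.*

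*(a) For $z\in\mathbb C$ and $y=\kappa|z|$, we have $\|e^{zL}A\|\le e^{y+y^2/2}\|A\|$. If $B$ is supported at distance at least $r\ge1$ from the interval, then*
$$\|[e^{zL}A,B]\|\le 4\|A\|\|B\|\,e^{2y+y^2/2}\,y^r/r!.$$

*(b) In every stationary state, for $\Omega\ge\kappa$,*
$$\nu(|E|\ge\Omega)\le2\|A\|^2e^{-(\Omega/\kappa-1)^2}.$$

*(c) In every stationary state, $\mathcal K(t)\le30\kappa^2t^2+\|A\|^2$.*

*(d) On a ring of any length $N\ge\max(\ell,3)$, normalized eigenvectors $\psi,\psi'$ with energy difference $\Omega\ge d\kappa$ satisfy*
$$|\langle\psi,A\psi'\rangle|\le d^{\ell+1}\|A\|\,e^{-\frac12(\Omega/(d\kappa)-1)^2}.$$

The next theorem shows that the order $\sqrt n$ is exact for the XYZ chain.

**Theorem 3.** *Let $H_{12}=\sum_{\alpha=1}^3J_\alpha\,\sigma^\alpha\otimes\sigma^\alpha$ with real couplings. Let $A=\sigma_0^\alpha$, where $J_\alpha\ne0$ and at least one other coupling is nonzero. Let $\omega$ be the Gibbs state at inverse temperature $0\le\beta<\infty$. There are $c,C>0$ such that, for all $n\ge1$ and all large $\Omega$,*
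$$b_n\le C\sqrt n,\qquad (b_1\cdots b_n)^{1/n}\ge c\sqrt n,$$
$$(cn)^n\le\mu_{2n}\le(Cn)^n,\qquad e^{-C\Omega^2}\le\nu(|E|\ge\Omega)\le e^{-c\Omega^2}.$$

The condition on the couplings is necessary. If it fails, $\sigma^\alpha_0$ is either conserved or a fermion bilinear in a free-fermion chain, and then $\|L^nA\|\le C^n$.

Theorem 3 implies that, for $0<\varepsilon<C$, at most $n\log(C/c)/\log(C/\varepsilon)$ indices $k\le n$ have $b_k\le\varepsilon\sqrt k$. We do not prove the bound $b_n\ge c\sqrt n$ for every individual $n$, nor the convergence of $b_n/\sqrt n$.

### 1.4 The idea

Boos, Jimbo, Miwa and Smirnov [BJMS] proved completeness of a fermionic basis for the XXZ chain. They use the adjoint action $\mathbf h^*(\zeta)$ of a staircase of $R$-matrices. It enlarges supports essentially to the right, while its inverse enlarges them essentially to the left. Their key step (Lemma 3.1 and Corollary 3.2) writes one element in two ways and intersects the two support bounds. Schur functions of the coefficients of $\mathbf h^*$ appear in their proof of linear independence.

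We apply the two-expression argument to these Schur functions themselves. The operator $\mathbf s_\lambda$ enlarges supports only by the height and width of $\lambda$. This leads to the bound $\|\mathbf s_\lambda A\|\le C^{|\lambda|}\|A\|$. Finally,
$$L^n=\sum_{\lambda\vdash n}f^\lambda\,\mathbf s_\lambda,\tag{3}$$
where $f^\lambda$ is the number of standard Young tableaux of shape $\lambda$, and $\sum_{\lambda\vdash n} f^\lambda\le n^{n/2}$.

We use no theorem of [BJMS]. In particular, we do not need the anticommutation relations assumed there. The standard facts on symmetric functions used below are in [M, Chapter I].

## 2. Proof of Theorem 1

Write $G_j=G_{j,j+1}$ and $U_{M,N}(u)=G_N(u)G_{N-1}(u)\cdots G_M(u)$. For $X\in\mathcal A$ define formal power series
$$\mathbf h(u)X=\sum_{p\ge0}u^p\,\mathbf h_pX=\lim U_{M,N}(u)\,X\,U_{M,N}(u)^{-1},$$
$$\sum_{p\ge0}(-u)^p\,\mathbf e_pX=\lim U_{M,N}(u)^{-1}X\,U_{M,N}(u).$$
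The limits are taken coefficientwise as $M\to-\infty$ and $N\to\infty$.

**Lemma 4.** *Each coefficient is eventually independent of $M$ and $N$. If $X\in\mathcal A_{[a,b]}$ and $m=b-a+1$, then*
$$\mathbf h_pX\in\mathcal A_{[a-1,b+p]},\qquad \mathbf e_pX\in\mathcal A_{[a-p,b+1]}.$$
*For every $0<\theta\le\frac12$,*
$$\|\mathbf h_pX\|,\ \|\mathbf e_pX\|\le(2\Gamma/\theta)^p\,4^{\theta m}\|X\|.\tag{4}$$

*Proof.* Write $\operatorname{Ad}G_j(u)=1+\sum_{k\ge1}u^k\mathcal G_j^{(k)}$. Cauchy's estimate gives $\|\mathcal G_j^{(k)}\|\le\Gamma^k$ on $\mathcal A$. Also, $\mathcal G_j^{(k)}$ kills every operator that acts trivially on the sites $j$ and $j+1$.

The coefficient of $u^p$ is the sum of the terms
$$\mathcal G_{j_s}^{(k_s)}\cdots\mathcal G_{j_1}^{(k_1)}X,\qquad j_1<\dots<j_s,\quad k_i\ge1,\quad \textstyle\sum_i k_i=p.$$
A term vanishes unless $j_1\ge a-1$ and $j_i\le b+i-1$ for all $i$. So only the $m+p$ bonds with $a-1\le j\le b+p-1$ occur. This proves stabilization and the support statement.

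The number of remaining terms is at most the coefficient of $u^p$ in $(1-u)^{-m-p}$. This coefficient is at most $\theta^{-p}(1-\theta)^{-m-p}$. Since $(1-\theta)^{-1}\le4^\theta\le2$, we obtain (4). The argument for $\mathbf e_p$ is the mirror image. ∎

By construction $\mathbf h_0=1$, $\mathbf h_1=L$, and $\sum_p(-u)^p\mathbf e_p=\mathbf h(u)^{-1}$.

**Lemma 5.** *The operators $\mathbf h_p$ commute.*

*Proof.* Factors on disjoint bonds commute, so
$$U_{M,N-1}(u)U_{M+1,N}(v)=\big(G_{N-1}(u)G_N(v)\big)\cdots\big(G_M(u)G_{M+1}(v)\big).$$
Repeated use of (2) gives
$$R_{N,N+1}\,U_{M,N-1}(u)U_{M+1,N}(v)=U_{M,N-1}(v)U_{M+1,N}(u)\,R_{M,M+1}.$$
Conjugate a fixed $X$ by both sides, and work to a fixed order in $u,v$. For large $-M$ and $N$, the two conjugations by $R$ act trivially, by Lemma 4. Hence $\mathbf h(u)\mathbf h(v)X=\mathbf h(v)\mathbf h(u)X$. ∎

The ring of symmetric functions is freely generated by the complete symmetric functions $h_p$. So $h_p\mapsto\mathbf h_p$ defines a homomorphism into $\operatorname{End}\mathcal A$. It sends the elementary symmetric function $e_p$ to $\mathbf e_p$.

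Let $\mathbf s_\lambda$ be the image of the Schur function $s_\lambda$. The identity $h_1^n=\sum_{\lambda\vdash n} f^\lambda s_\lambda$ gives (3). We write $\lambda'$ for the conjugate partition.

**Lemma 6 (two expressions).** *$\mathbf s_\lambda$ maps $\mathcal A_{[a,b]}$ into $\mathcal A_{[a-\lambda_1',\,b+\lambda_1]}$.*

*Proof.* The Jacobi–Trudi formulas give
$$\mathbf s_\lambda=\det(\mathbf h_{\lambda_i-i+j})_{i,j\le\lambda'_1}=\det(\mathbf e_{\lambda'_i-i+j})_{i,j\le\lambda_1}.$$
Each term of the first determinant has $\lambda_1'$ factors, and each factor extends the support at most one site to the left. Each term of the second has $\lambda_1$ factors, and each factor extends it at most one site to the right. Intersect the two bounds. ∎

**Proposition 7.** *If $A$ is supported on an interval of $\ell$ sites and $|\lambda|=n\ge1$, then*
$$\|\mathbf s_\lambda A\|\le\big(128\,\Gamma(1+\ell/\sqrt n)\big)^n\|A\|.$$

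*Proof.* Take $\|A\|=1$ and fix $0<\theta\le\frac12$. We show by induction on $n=|\lambda|$ that
$$\|\mathbf s_\lambda A\|\le B_n:=(16\Gamma/\theta)^n\,16^{\theta\ell\sqrt n}.\tag{5}$$
The case $n=0$ is trivial.

Suppose first that $r:=\lambda_1\ge\lambda_1'$, so that $r\ge\sqrt n$. Put $\mu=(\lambda_2,\lambda_3,\dots)$. Expanding the first Jacobi–Trudi determinant along its first row gives $s_\lambda=\sum_k(-1)^kh_{r+k}\,s_{\mu/(1^k)}$. By Pieri's rule,
$$\mathbf s_\lambda A=\sum_\tau(-1)^{|\mu|-|\tau|}\,\mathbf h_{n-|\tau|}\,\mathbf s_\tau A,$$
where $\tau$ runs over the partitions obtained by removing at most one box from each row of $\mu$. There are at most $2^r$ such $\tau$.

For each of them, $p:=n-|\tau|\ge r\ge\sqrt n$, so $\sqrt{|\tau|}\le\sqrt n-\frac12$. By Lemma 6, $\mathbf s_\tau A$ is supported on at most $\ell+2r$ consecutive sites. Thus (4) and the induction hypothesis give
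$$\|\mathbf h_p\mathbf s_\tau A\|\le(2\Gamma/\theta)^p\,4^{\theta\ell+r}\,(16\Gamma/\theta)^{n-p}\,16^{\theta\ell(\sqrt n-1/2)}=8^{-p}4^rB_n\le2^{-r}B_n.$$
Summing over $\tau$ proves (5). If $\lambda_1'>\lambda_1$, use the second determinant, exchanging rows with columns and $\mathbf h$ with $\mathbf e$.

Finally choose $\theta=\sqrt n/(2\ell+2\sqrt n)$ in (5). Then $16^{\theta\ell\sqrt n}\le4^n$, and the proposition follows. ∎

There are at most $2^{n-1}$ partitions of $n$, and $\sum_{\lambda\vdash n}(f^\lambda)^2=n!$. By Cauchy–Schwarz,
$$\sum_{\lambda\vdash n}f^\lambda\le(2^{n-1}n!)^{1/2}\le n^{n/2}.$$
Together with (3) and Proposition 7, this proves Theorem 1. ∎

## 3. Proof of Theorem 2

**(a)** By (3),
$$e^{zL}A=\sum_\lambda\frac{f^\lambda z^{|\lambda|}}{|\lambda|!}\,\mathbf s_\lambda A,\qquad\text{where }\|\mathbf s_\lambda A\|\le\kappa^{|\lambda|}\|A\|.\tag{6}$$
The sum $\sum_{\lambda\vdash n}f^\lambda$ counts the involutions of $n$ letters. Hence $\sum_\lambda f^\lambda y^{|\lambda|}/|\lambda|!=e^{y+y^2/2}$, which gives the first bound.

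By Lemma 6, $\mathbf s_\lambda A$ commutes with $B$ unless $\lambda_1\ge r$ or $\lambda_1'\ge r$. With $\mu=(\lambda_2,\lambda_3,\dots)$ we have $f^\lambda\le\binom{|\lambda|}{\lambda_1}f^\mu$. Therefore
$$\sum_{\lambda_1\ge r}\frac{f^\lambda y^{|\lambda|}}{|\lambda|!}\le e^{y+y^2/2}\sum_{p\ge r}\frac{y^p}{p!}\le e^{2y+y^2/2}\,\frac{y^r}{r!}.$$
The same estimate holds for the sum over $\lambda_1'\ge r$. The second bound follows.

**(b)** For real $s$,
$$\int e^{2sE}d\nu\le\|e^{sL}A\|^2\le\|A\|^2e^{2\kappa|s|+\kappa^2s^2}.$$
Apply Markov's inequality with $s=\pm(\Omega-\kappa)/\kappa^2$.

**(c)** Subtract from $e^{itE}$ its Taylor polynomial of degree $n-1$. Bessel's inequality and Theorem 1 give
$$\sum_{k\ge n}|\varphi_k(t)|^2\le \frac{t^{2n}\mu_{2n}}{n!^2}\le\|A\|^2\Big(\frac{e\kappa|t|}{\sqrt n}\Big)^{2n}.$$
The left side is always at most $1$. It is at most $4^{-n}\|A\|^2$ when $n>4e^2\kappa^2t^2$. Sum over $n\ge1$.

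**(d)** Let $H_N$ be the Hamiltonian of the ring. For a one-site operator $X$, let $X^{(j)}$ denote $X$ acting at site $j\bmod N$. Define a linear map $\mathcal W$ from $\mathcal A$ to operators on the ring by the ordered product
$$\mathcal W(X_a\otimes\cdots\otimes X_b)=X_a^{(a)}X_{a+1}^{(a+1)}\cdots X_b^{(b)}.$$

We claim that $[H_N,\mathcal WX]=\mathcal WLX$. Write $H_{12}=\sum_i Y_i\otimes Z_i$. Then
$$[H_N,X^{(j)}]=\sum_i\big(Y_i^{(j-1)}[Z_i,X]^{(j)}+[Y_i,X]^{(j)}Z_i^{(j+1)}\big).$$
Apply the Leibniz rule to the ordered product and collect the terms of each bond. The claim follows from the identity
$$XY\otimes[Z,X']+[Y,X]\otimes ZX'=[Y\otimes Z,X\otimes X'].$$

An operator $X$ on $m$ sites can be expanded in an orthogonal basis of $d^{2m}$ tensor products of unitaries. The map $\mathcal W$ sends each of these to a unitary, so $\|\mathcal WX\|\le d^m\|X\|$ by Cauchy–Schwarz.

Now apply $\mathcal W$ to each term of (6), using Lemma 6 and $\lambda_1+\lambda_1'\le|\lambda|+1$. We get
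$$\|e^{sH_N}Ae^{-sH_N}\|\le d^{\ell+1}\|A\|\,e^{y+y^2/2},\qquad y=d\kappa|s|.$$
Take the matrix element between $\psi$ and $\psi'$, and optimize over real $s$. ∎

## 4. A lower bound for the XYZ chain

From now on $c$ and $C$ denote positive constants independent of $n$, which may change from line to line. The goal of this section is the following.

**Proposition 8.** *Under the assumptions of Theorem 3, let $\mathcal N$ be a suitable one of the sets $\{a^2:a\ge1\}$ and $\{a(a+1):a\ge1\}$. Then every monic polynomial $P$ of degree $n\in\mathcal N$ satisfies*
$$\|P(L)\sigma_0^\alpha\|\ge(c\sqrt n)^n.$$

In each case we find a matrix element that vanishes on $L^k\sigma_0^\alpha$ for $k<n$ and is large for $k=n$. Its size comes from the hook length formula. For an $a\times b$ rectangle with $b\in\{a,a+1\}$ and $n=ab$,
$$f^{(b^a)}\ge \frac{n!}{(a+b)^n}\ge\Big(\frac{\sqrt n}{3e}\Big)^n.\tag{7}$$

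Global rotations permute the axes. Conjugation by a Pauli matrix on all odd sites changes the signs of two couplings. After rescaling, it therefore suffices to treat three cases.

- **Case I.** $(J_1,J_2,J_3)=(1,1,\Delta)$ with $\Delta\in\mathbb R$, and $\alpha=1$.
- **Case II.** $(J_1,J_2,J_3)=(1,1,\Delta)$ with $\Delta\ne0,\pm1$, and $\alpha=3$.
- **Case III.** $J_1>J_2>|J_3|$, and $J_\alpha\ne0$.

When all three couplings have the same absolute value, every $\alpha$ reduces to Case I.

### 4.1 A counting lemma, and Case I

Let $I\subset\mathbb Z$ be a finite interval. Consider the space with orthonormal basis $|M)$ indexed by the particle configurations $M\subset I$. Let $T$ be the sum of all moves of one particle one step to the right onto an empty site. Let $N_j$ count the particles at sites $>j$. Let $\sigma_0^+$ add a particle at site $0$ if that site is empty, and give zero otherwise. Write $\nabla g(k)=g(k+1)-g(k)$.

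**Lemma 9.** *(i) Let $I=[1-a,a]$, $U=[1,a]$, $V=[1-a,0]$ and $n=a^2$. For every function $g$,*
$$(U|\operatorname{ad}_T^n g(N_0)|V)=(-1)^nf^{(a^a)}\,\nabla^ag(0),\qquad (U|\operatorname{ad}_T^ng(N_{-1})|V)=0.$$

*(ii) Let $I\supset[-a,a]$, $U=[0,a]$, $V=[-a,-1]$ and $n=a(a+1)$. Then*
$$|(U|\operatorname{ad}_T^n\sigma_0^+|V)|=2^af^{((a+1)^a)}.$$

*Proof.* Identify $|M)$ with the increasing wedge product of the basis vectors $\epsilon_i\in\mathbb C^I$, $i\in M$. Then $T$ is the derivation induced by the right shift $S$ of $\mathbb C^I$. Let $\Pi_j$ be the projection onto the sites $>j$. The operator $e^{tT}z^{N_j}e^{-tT}$ is the exterior power of $1+(z-1)K_j$, where $K_j=e^{tS}\Pi_je^{-tS}$.

We also use the following standard count. The sequences of moves that translate a block of $a$ particles by $b$ sites correspond to the standard tableaux of shape $(b^a)$.

(i) Since $U\cap V=\emptyset$,
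$$(U|e^{tT}z^{N_j}e^{-tT}|V)=(z-1)^a\det(K_j)_{U,V}.$$
For $j=-1$ we have $K_{-1}\epsilon_0=\epsilon_0$, so this minor has a zero column.

For $j=0$, compare the coefficients of $z^a$. The only $a$-particle configuration with $N_0=a$ is $U$. So the minor equals $(U|e^{-tT}|V)=(-t)^nf^{(a^a)}/n!$.

This proves (i) for $g(k)=z^k$. These functions span all functions on $\{0,\dots,a\}$.

(ii) On $a$-particle states, $\sigma_0^+=(-1)^aB(-1)$, where $B(z)\psi=\epsilon_0\wedge z^{N_0}\psi$. The number $(U|e^{tT}B(z)e^{-tT}|V)$ is a determinant. Its columns are the restrictions to $U$ of $e^{tS}\epsilon_0$ and of $(z-1)K_0\epsilon_i$ for $i\in V$. So it equals $(z-1)^a$ times its coefficient of $z^a$.

Particles move only to the right, so only the intermediate configuration $[1,a]$ contributes to that coefficient. The coefficient is therefore $([1,a]|e^{-tT}|V)=(-t)^nf^{((a+1)^a)}/n!$. Set $z=-1$. ∎

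*Proof of Proposition 8 in Case I.* Regard up spins as particles. Take $U,V,n$ as in Lemma 9(ii), with $I=[-n-1,n+1]$. The Hamiltonian on $I$ is $2T+2T^*$ plus a diagonal operator.

The sum of the particle positions is larger by $n$ in $U$ than in $V$. The operator $\sigma_0^1$ preserves this sum, $T$ raises it by one, and the other terms do not raise it. Hence $(U|L^k\sigma_0^1|V)=0$ for $k<n$, and
$$(U|L^n\sigma_0^1|V)=2^n(U|\operatorname{ad}_T^n\sigma_0^+|V).$$
Apply Lemma 9(ii) and (7). ∎

### 4.2 Product vectors indexed by paths

For Cases II and III we use an algebraic form of Baxter's vertex–face product vectors [B2]. We prove the identities that we need.

Put $v(s)=(1,s)^{\mathsf T}$ and $v'=(0,1)^{\mathsf T}$, and write $\langle s\rangle=\|v(s)\|$. Direct calculation gives
$$\sigma^\alpha v(s)=\phi_\alpha(s)\,v'-\tfrac12\phi_\alpha'(s)\,v(s),\tag{8}$$
where $\phi_1=1-s^2$, $\phi_2=i(1+s^2)$ and $\phi_3=-2s$. Define the symmetric polynomial
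$$F(s,t)=\sum_\alpha J_\alpha\,\phi_\alpha(s)\phi_\alpha(t).$$

A complex sequence $(x_k)_{k\in\mathbb Z}$ is an *orbit* if, for every $k$, the polynomial $F(x_k,t)$ is a constant multiple of $(t-x_{k-1})(t-x_{k+1})$. Two orbits $x,y$ form an *admissible pair* if
$$\inf_k\frac{|F(x_k,y_k)|}{\langle x_k\rangle^2\langle y_k\rangle^2}>0.\tag{9}$$
Fix an admissible pair.

The chordal distance $\delta(s,t)=|s-t|/(\langle s\rangle\langle t\rangle)$ is at most $1$. The coefficients of $F(x_k,\cdot)$ are $O(\langle x_k\rangle^2)$. By Jensen's formula, its leading coefficient is therefore $O\big(\langle x_k\rangle^2/(\langle x_{k-1}\rangle\langle x_{k+1}\rangle)\big)$. Thus (9) gives $\delta(y_k,x_{k-1})\,\delta(y_k,x_{k+1})\ge c$, and so
$$\delta(x_j,y_k)\ge c\quad\text{whenever }|j-k|=1.\tag{10}$$
In particular the weights
$$\gamma_k^\pm=\frac{F(x_k,y_k)}{(x_{k\pm1}-y_k)(y_{k\pm1}-x_k)}$$
are well defined. By (9) and $\delta\le1$,
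$$|\gamma_k^-|\,\langle x_{k-1}\rangle\langle y_{k-1}\rangle\ge c\,\langle x_k\rangle\langle y_k\rangle.\tag{11}$$

Let $n=a^2$ and $I=[-n-1,n+1]$. A *path* is an integer sequence $(m_j)_{j=-n-2}^{n+1}$ with steps $\pm1$. The step from $m_{j-1}$ to $m_j$ belongs to the site $j\in I$. Its *level* is $\min(m_{j-1},m_j)$.

For $w\in\mathbb C^2$ let $w^\flat$ be the covector $\det(w,\cdot)$, so that $v(t)^\flat v(s)=s-t$. Attach to a path $m$ a product vector $|m\rangle$ and a product covector $\langle m|$, with the following factors.

| step at level $k$ | factor of the vector | factor of the covector |
|---|---|---|
| up | $v(x_k)$ | $v(y_k)^\flat$ |
| down | $v(y_k)$ | $v(x_k)^\flat$ |

The covector $\langle m|$ is not the adjoint of $|m\rangle$. If paths $p$ and $r$ take opposite steps at the same level at some site, then the factors of $\langle p|$ and $|r\rangle$ at that site pair to zero. We call such a site a *crossing*.

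A *flip* raises an interior valley of a path by $2$, or lowers an interior peak by $2$. If the two steps before the flip have level $k$, its weight is $\gamma_k^+$ for a valley and $\gamma_k^-$ for a peak. Write $\gamma(m,m')$ for the weight of the flip from $m$ to $m'$.

**Lemma 10.** *Let $X\in\mathcal A_{[-n,n]}$. Suppose that the factors of $\langle p|$ and $|r\rangle$ have nonzero pairing at both end sites of $I$. Then*
$$\langle p|LX|r\rangle=\sum_{p'}\gamma(p,p')\langle p'|X|r\rangle-\sum_{r'}\gamma(r,r')\langle p|X|r'\rangle+c_{p,r}\langle p|X|r\rangle,\tag{12}$$
*where the sums run over all flips and $c_{p,r}$ is a scalar.*

*Proof.* Consider a step whose vector is $v(s)$. Let $s^+$ and $s^-$ be the parameters that the next and previous steps would have on a straight path. Thus $s^\pm=x_{k\pm1}$ for an up step at level $k$, and $s^\pm=y_{k\mp1}$ for a down step. Write
$$F(s,t)=a_s(t-s^+)(t-s^-),\qquad \xi_s=\tfrac12a_s(s^--s^+).$$
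The numbers $a_s$ and $\xi_s$ depend only on the step.

Take two consecutive steps with parameters $s,t$. By (8), modulo multiples of $v(s)\otimes v(t)$,
$$\begin{aligned}H_{12}\,v(s)\otimes v(t)&\equiv F\,v'\otimes v'-\tfrac12\partial_tF\;v'\otimes v(t)-\tfrac12\partial_sF\;v(s)\otimes v'\\&=\xi_s\,v'\otimes v(t)-\xi_t\,v(s)\otimes v'+Y,\end{aligned}$$
where
$$Y=F(s,t)\,v'\otimes v'+a_s(s^+-t)\,v'\otimes v(t)+a_t(t^--s)\,v(s)\otimes v'.$$

If the two steps have the same direction, then $t=s^+$ and $s=t^-$, so $Y=0$.

Otherwise the flipped pair of steps has the vector
$$v(t^+)\otimes v(s^-)=\big(v(s)+(t^+-s)v'\big)\otimes\big(v(t)+(s^--t)v'\big).$$
The flip has weight $\gamma=F(s,t)/((t^+-s)(s^--t))$. The two factorizations of $F(s,t)$ give
$$\gamma(t^+-s)=a_s(s^+-t),\qquad \gamma(s^--t)=a_t(t^--s).$$
Hence $Y\equiv\gamma\,v(t^+)\otimes v(s^-)$.

Now sum over the bonds of $I$. The $\xi$-terms telescope. So the Hamiltonian $H_I$ sends $|r\rangle$ to the sum of $\sum_{r'}\gamma(r,r')|r'\rangle$, a multiple of $|r\rangle$, and two product vectors that differ from $|r\rangle$ only at an end site. Since $X$ is trivial at the end sites and the pairings there are nonzero, these last two vectors contribute multiples of $\langle p|X|r\rangle$.

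The same computation applies to $\langle p|H_I$. Indeed, $w^\flat\sigma^\alpha=-(\sigma^\alpha w)^\flat$, and the weights $\gamma_k^\pm$ are symmetric under $x\leftrightarrow y$. ∎

### 4.3 The first nonzero matrix element

Put $A=\sigma_0^\alpha$ and $\phi=\phi_\alpha$, and define
$$Q_k=\phi'(y_k)-\phi(y_k)\,\frac{\partial_tF(x_k,y_k)}{F(x_k,y_k)}.\tag{13}$$

**Lemma 11.** *The sequence $Q$ is bounded. There is $c>0$ such that, for all $a\ge1$, all $k_0\in\mathbb Z$ and all monic $P$ of degree $n=a^2$,*
$$\|P(L)A\|\ge c^n f^{(a^a)}\,\Big|\sum_{i=0}^{a-1}(-1)^i\binom{a-1}{i}Q_{k_0+2i}\Big|.$$

*Proof.* **Step 1: lower orders vanish.** For paths $p,r$ with $p=r-1$ at both endpoints, put
$$D(p,r)=\tfrac12\sum_j\max(p_j+1-r_j,\,0).$$
We claim that $\langle p|L^kA|r\rangle=0$ whenever $k\le n$ and $k<D(p,r)$.

The difference $p_j-r_j$ is odd and changes by $0$ or $\pm2$ at each step. If $D>0$, it passes from $-1$ to $1$ and back, so there are at least two crossings. One of them is not at site $0$. This proves the claim for $k=0$.

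For the induction step, note that $L^kA$ is trivial at the end sites. So the matrix element is zero if an end pairing vanishes. Otherwise apply (12), using the fact that a flip changes $D$ by at most one.

**Step 2: the leading order.** Define two paths by
$$m_j^-=k_0+|j|,\qquad m_j^+=k_0+2a-|j|\qquad(|j|\le a),$$
with any common continuation outside $[-a,a]$. Then $D(m^+-1,m^-)=n$. By Step 1,
$$Z:=\langle m^+-1|P(L)A|m^-\rangle=\langle m^+-1|L^nA|m^-\rangle.$$

Apply (12) $n$ times. By Step 1, only flips that decrease $D$ contribute. These flips lower $m^+$ or raise $m^-$, preserving their order, until the two meet in a path $m$ with $m^-\le m\le m^+$. The end pairings remain nonzero throughout, by (10).

Let $W(m)$ be the product of the weights of these flips and of $\langle m-1|m\rangle$. It depends only on $m$, because $m$ determines the levels of the flips made at each position. Put
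$$g(m)=\frac{\langle m-1|A|m\rangle}{\langle m-1|m\rangle}.$$

Encode $m$ by the set of its down steps in $[1-a,a]$. Then $m^+$ and $m^-$ become the configurations $U$ and $V$ of Lemma 9(i), and raising flips become the moves of $T$. Each flip of the vector carries a minus sign in (12). Therefore
$$Z=(U|\operatorname{ad}_T^n(Wg)|V),\tag{14}$$
where $Wg$ acts diagonally.

**Step 3: $W$ is constant.** Let $m'$ arise from $m$ by raising a valley at level $k$. Apart from common factors, $W(m)$ and $W(m')$ are respectively
$$\gamma_k^-(y_k-x_{k-1})(x_k-y_{k-1})\qquad\text{and}\qquad\gamma_k^+(x_{k+1}-y_k)(y_{k+1}-x_k).$$
Both equal $F(x_k,y_k)$. So $W$ is constant.

Evaluate $W$ at $m=m^-$. Use (10) at each of the $2n+3$ sites and (11) for each of the $n$ flips. This gives
$$|W|\ge c^n\,\big\|\langle m^+-1|\big\|\;\big\||m^-\rangle\big\|.\tag{15}$$

**Step 4: the function $g$.** It depends only on the step at site $0$, and it is bounded by (10). Since $\phi$ has degree at most two, (8) gives
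$$\frac{v(t)^\flat\sigma^\alpha v(s)}{s-t}=\frac{\phi(s)}{s-t}-\frac{\phi'(s)}2=\frac{\phi(t)}{s-t}+\frac{\phi'(t)}2.$$
Suppose that $m_{-1}=k+1$. The values of $g$ for $m_0=k+2$ and for $m_0=k$ are then
$$\frac{\phi(y_k)}{x_{k+1}-y_k}+\frac{\phi'(y_k)}2\qquad\text{and}\qquad\frac{\phi(y_k)}{y_k-x_{k-1}}-\frac{\phi'(y_k)}2.$$
Their difference is $Q_k$. In particular $Q$ is bounded.

Choose a function $g_1$ with $g_1(k+2)-g_1(k)=Q_k$. Then $g(m)=g_1(m_0)+g_2(m_{-1})$ for some function $g_2$. In the particle description, $m_0=k_0+2N_0$ and $m_{-1}=k_0-1+2N_{-1}$. By (14) and Lemma 9(i),
$$Z=\pm W f^{(a^a)}\sum_{i=0}^{a-1}(-1)^i\binom{a-1}{i}Q_{k_0+2i}.$$
Now (15) gives the lemma. ∎

**Lemma 12.** *If $(u_j)_{j\in\mathbb Z}$ is bounded and not constant, there is $c>0$ such that $\|\nabla^m u\|_\infty\ge c^{m+1}$ for all $m\ge0$.*

*Proof.* The series $\hat u=\sum_j u_je^{-ij\vartheta}$ is a distribution on the circle, and $|\langle\hat u,\psi\rangle|\le C\|u\|_\infty\|\psi\|_{C^2}$ with an absolute constant $C$. If $\hat u$ were supported at $0$, then $u$ would be a bounded polynomial, hence constant. So there is a smooth $\psi$, vanishing near $0$, with $\langle\hat u,\psi\rangle=1$. Then
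$$1=\big\langle\widehat{\nabla^mu},\,(e^{i\vartheta}-1)^{-m}\psi\big\rangle\le C_1^{m+1}\|\nabla^mu\|_\infty,$$
with $C_1$ independent of $m$. ∎

By Lemmas 11 and 12 and by (7), Proposition 8 holds with $\mathcal N=\{a^2:a\ge1\}$ as soon as there is **an admissible pair with $Q_{k+2}\ne Q_k$ for some $k$**. It remains to construct such pairs.

### 4.4 Choice of orbits

**Case II.** Write $2\Delta=q+q^{-1}$. Then $q^4\ne1$, and either $q$ is real or $|q|=1$. We have $F(s,t)=-2(t-qs)(t-q^{-1}s)$. So $x_k=q^k$ and $y_k=\zeta q^{-k}$ are orbits.

Take $\zeta\notin\mathbb R$ with $|\zeta|\ne1$. If $|q|=1$, then $|F(x_k,y_k)|\ge2(|\zeta|-1)^2$, so (9) holds. If $q$ is real, the ratio in (9) never vanishes and tends to $2$ as $k\to\pm\infty$, so (9) holds again.

Formula (13) gives
$$Q_k=\chi(\zeta q^{-2k}),\qquad\chi(z)=\frac{2(z^2-1)}{(z-q)(z-q^{-1})}.$$
Since $q^4\ne1$, the function $\chi(z)$ has a pole at $z=q$, while $\chi(zq^{-4})$ does not. So $Q_0\ne Q_2$ for all but finitely many $\zeta$.

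**Case III.** On the unit circle,
$$F(e^{i\vartheta},e^{i\psi})=4e^{i(\vartheta+\psi)}\big(J_3-J_1\sin\vartheta\sin\psi-J_2\cos\vartheta\cos\psi\big).$$
Since $J_1>J_2>|J_3|$, the polynomial $F(e^{i\vartheta},\cdot)$ has two distinct roots on the unit circle for every real $\vartheta$. By the symmetry of $F$, any $x_0$ on the circle therefore extends to an orbit $x_k=e^{i\vartheta_k}$ on the circle.

Take $y=x$. Then $F(x_k,x_k)=-4x_k^2w_k$, where
$$w_k=J_1\sin^2\vartheta_k+J_2\cos^2\vartheta_k-J_3\ge J_2-J_3>0.$$
So (9) holds. On the diagonal, $\partial_tF$ is half the derivative of $s\mapsto F(s,s)$. Formula (13) then gives
$$Q_k=-\frac2{w_k}\times\begin{cases}(J_2-J_3)\cos\vartheta_k,&\alpha=1,\\(J_1-J_3)\sin\vartheta_k,&\alpha=2,\\ i(J_1-J_2)\sin\vartheta_k\cos\vartheta_k,&\alpha=3.\end{cases}$$

For $\alpha=1$ take $\vartheta_0=\pi/2$. Then $\sin\vartheta_{\pm1}=J_3/J_1$, and the two cosines are opposite and nonzero.

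For $\alpha=2,3$ take $\vartheta_0=0$. Then $\cos\vartheta_{\pm1}=J_3/J_2$, and the two sines are opposite and nonzero.

In each case $Q_1=-Q_{-1}\ne0$; for $\alpha=3$ this uses $J_3\ne0$. This completes the proof of Proposition 8. ∎

## 5. Proof of Theorem 3

**Passing to the Gibbs state.** We first show that, for $X$ supported on an interval of $m$ sites,
$$\omega(X^*X)\ge c^m\|X\|^2.\tag{16}$$
In a large finite volume write $H=H_0+V$, where $V$ consists of the two bonds leaving the interval. Araki's estimate [A] bounds $\|e^{sH_0}Ve^{-sH_0}\|$ for $0\le s\le\beta/2$, uniformly in the volume and the interval.

The operator $B(s)=e^{sH_0}e^{-sH}$ satisfies $B'=-e^{sH_0}Ve^{-sH_0}B$. By Grönwall's inequality, $B(\beta/2)$ and its inverse are uniformly bounded. Since
$$e^{-\beta H}=e^{-\beta H_0/2}B(\beta/2)B(\beta/2)^*e^{-\beta H_0/2},$$
we get $C^{-1}e^{-\beta H_0}\le e^{-\beta H}\le Ce^{-\beta H_0}$.

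Hence the reduced density matrix of the interval is at least $C^{-2}2^{-m}e^{-2\beta m\|H_{12}\|}$ times the identity. Passing to the infinite-volume limit proves (16).

Combining (1), (16), Theorem 1 and Proposition 8, we obtain constants $c_0,C_0>0$ with
$$\|E^n\|_\nu\le(C_0\sqrt n)^n\quad(n\ge1),\qquad\|P\|_\nu\ge(c_0\sqrt n)^n\quad(P\text{ monic},\ \deg P=n\in\mathcal N).\tag{17}$$
In particular $\nu$ has infinite support. Note also that for every $m\ge1$ there is $n\in\mathcal N$ with $m<n\le4m$.

**Upper bound on $b_m$.** Let $n\in\mathcal N$. Let $\xi$ be a zero of $P_n$ of largest modulus $R$, and put $S=P_n/(E-\xi)$. Orthogonality gives $\int ES^2d\nu=\xi\int S^2d\nu$, so $\|ES\|_\nu\ge R\|S\|_\nu$.

By Cauchy–Schwarz, the ratios $\|E^{j+1}S\|_\nu/\|E^jS\|_\nu$ are nondecreasing in $j$. Since $ES$ is monic of degree $n$,
$$\|E^{2n+1}S\|_\nu\ge R^{2n}\|ES\|_\nu\ge R^{2n}(c_0\sqrt n)^n.$$
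On the other hand, $|ES|\le(|E|+R)^n\le2^n(|E|^n+R^n)$. So (17) gives
$$\|E^{2n+1}S\|_\nu\le2^n\big((C_0\sqrt{3n})^{3n}+R^n(C_0\sqrt{2n})^{2n}\big).$$
Compare the two bounds and take $n$-th roots. With $u=R/\sqrt n$ we find
$$c_0u^2\le2\big(3^{3/2}C_0^3+2C_0^2u\big).$$
Hence $R\le C_1\sqrt n$, and we may assume $C_1\ge c_0$.

The zeros of $P_n$ are the eigenvalues of the $n\times n$ Jacobi matrix, whose off-diagonal entries are $b_1,\dots,b_{n-1}$. So $b_m\le R$ for $m<n$. Choosing $n\in\mathcal N\cap(m,4m]$ gives $b_m\le2C_1\sqrt m$ for every $m$.

**Lower bound on the product.** With the same choice of $n$,
$$b_1\cdots b_m=\frac{\|P_n\|_\nu}{b_{m+1}\cdots b_n}\ge\frac{(c_0\sqrt n)^n}{(2C_1\sqrt n)^{n-m}}\ge\Big(\frac{c_0}{2C_1}\Big)^{4m}(2C_1\sqrt m)^m=(c_1\sqrt m)^m$$
for a constant $c_1>0$. Since $\mu_{2m}\ge\|P_m\|_\nu^2$, both moment bounds follow.

**Tails.** The upper bound is Theorem 2(b). For the lower bound, Cauchy–Schwarz gives
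$$\mu_{2n}\le\Omega^{2n}+\mu_{4n}^{1/2}\,\nu(|E|\ge\Omega)^{1/2}.$$
Take $n=\lceil(2\Omega/c_1)^2\rceil$, so that $\Omega^{2n}\le\mu_{2n}/4$. Then
$$\nu(|E|\ge\Omega)\ge\frac9{16}\,\frac{\mu_{2n}^2}{\mu_{4n}}\ge\frac9{16}\Big(\frac{c_1}{\sqrt2\,C_0}\Big)^{4n}\ge e^{-C\Omega^2}$$
for all large $\Omega$. This completes the proof of Theorem 3. ∎
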